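\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}
\title{Moments of random caustics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We estimate the $L^p$ norms of semiclassical Lagrangian distributions associated to a random Lagrangian submanifold of $T^*\RR^n$. Their moments are dominated by rare, highly degenerate caustics, and grow at rates known as Berry's twinkling exponents. For $n=2$, the case of light in three-dimensional space, we determine these exponents for every $p$: the only singularities that matter are $x^d+y^d$ and $x^{d+1}+y^d$. We prove the analogous formula in every dimension for large $p$. No stability, simplicity or classification of the caustics is used. As a by-product we find the convergence exponent in Tarry's problem, in any number of variables, for all large degrees.
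\end{abstract}
\maketitle

\section{Introduction}

Let $H$ be a smooth real function on $\RR^n$ and let $a\in C_c^\infty(\RR^n)$. The family
\begin{equation}\label{eq:u}
u_h(x)=h^{-n/2}\int a(\xi)\,e^{i(x\cdot\xi-H(\xi))/h}\,d\xi,\qquad h\downarrow0,
\end{equation}
is an $L^2$-bounded Lagrangian distribution with respect to $\mathcal L=\{(H'(\xi),\xi)\}$. It is the microlocal model for quasimodes on the invariant tori of integrable and KAM systems. For $n=2$ it also describes light that has crossed a refracting screen.

The size of $u_h$ is governed by the singularities of the projection of $\mathcal L$ to the base. Near a stable simple singularity of order $\kappa$ one has $|u_h|\lesssim h^{-\kappa}$ \cite{Ar,Du}. Gomes and Wunsch \cite{GW} extended this bound, with a factor $h^{-n\delta/2}$, to distributions that concentrate on $\mathcal L$ only at a rate $h^{1-\delta}$. Beyond Arnol'd's simple singularities there are moduli and no finite classification. Uniform sup-norm bounds are still available for analytic phases in two variables \cite{Ka}.

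In this paper we ask for the $L^p$ norms of $u_h$ when $\mathcal L$ is random. The question was raised by Berry \cite{Be}, in connection with the twinkling of starlight. Averaging over $H$ brings in caustics of every codimension. A more degenerate caustic is brighter but less likely, and Berry proposed that the $p$-th moment grows like $h^{-\nu(p)}$, where $\nu(p)$ is set by the singularity that best balances the two effects. He predicted the exponents for $n=1$ (see also Hannay \cite{Ha}). For $n=2$ he predicted the first dozen or so even moments, by comparing the entries of Arnol'd's lists. The same competition appears in the moments of eigenfunctions of integrable systems \cite{BHO}. The difficulty for $n\ge2$ is that the competitors cannot be listed, and to our knowledge neither a formula for all $p$ nor a proof has been given.

\begin{definition}
A \emph{nondegenerate random phase} is a Gaussian random element $H$ of $C^\infty(\RR^n;\RR)$, of arbitrary mean, whose Taylor polynomial of every order at every point has invertible covariance.
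\end{definition}

Any smooth stationary Gaussian field whose spectral measure has a density is an example.

We show that the winners are sums of powers with nearly equal exponents. For $d\ge2$ and $0\le j\le n$, let
\[
g_{d,j}(\xi)=\xi_1^{d+1}+\dots+\xi_j^{d+1}+\xi_{j+1}^d+\dots+\xi_n^d,\qquad
A_{d,j}=\frac j{d+1}+\frac{n-j}d .
\]
Write $N_d=\binom{n+d}{n}$ and $S_d=\binom{n+d}{n+1}$. The order of the caustic of $g_{d,j}$, and the exponent measuring its rarity, are
\[
\kappa_{d,j}=\frac n2-A_{d,j},\qquad
\gamma_{d,j}=N_d-1-(S_d+1)A_{d,j}-\frac{j(n-j)}{d(d+1)} .
\]
Set
\[
\nu_n(p)=\max_{d,j}\,\big(p\,\kappa_{d,j}-\gamma_{d,j}\big),\qquad d_0=2(n+1)^2 .
\]

\begin{theorem}\label{thm:main}
Let $H$ be a nondegenerate random phase, let $a\not\equiv0$, and let $\Omega\subset\RR^n$ be open, bounded and nonempty. Assume that either
\begin{enumerate}
\item $n=2$ and $p\ge2$, or
\item $n\ge3$ and $p\ge S_{d_0}$.
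\end{enumerate}
Then for every $\ep>0$ and all sufficiently small $h$,
\[
h^{-\nu_n(p)+\ep}\le \EE\,\|u_h\|_{L^p(\Omega)}^p\le h^{-\nu_n(p)-\ep}.
\]
The upper bound also holds for $\EE|u_h(x)|^p$, uniformly in $x\in\RR^n$. The lower bound holds for all $n$ and all $p\ge2$.
\end{theorem}

For $n=2$ the dominant singularity changes exactly at $p=\binom{d+2}3$ and $p=\binom{d+2}3+2$, $d\ge2$. The first cases are given in Table~\ref{table}. Simple singularities account only for $p\le12$.

\begin{table}[h]
\renewcommand{\arraystretch}{1.3}
\[
\begin{array}{||l|l|l|l||}\hline\hline
\text{Range of }p&\text{Germ}&\text{Type}&\nu_2(p)\\ \hline
{[2,4]}&x^2+y^2&A_1&0\\ \hline
{[4,6]}&x^3+y^2&A_2&p/6-2/3\\ \hline
{[6,10]}&x^3+y^3&D_4&p/3-5/3\\ \hline
{[10,12]}&x^4+y^3&E_6&5p/12-5/2\\ \hline
{[12,20]}&x^4+y^4&X_9&p/2-7/2\\ \hline
{[20,22]}&x^5+y^4&W_{12}&11p/20-9/2\\ \hline
{[22,35]}&x^5+y^5&N_{16}&3p/5-28/5\\ \hline\hline
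\end{array}
\]
\caption{Dominant caustics and twinkling exponents for $n=2$.}\label{table}
\end{table}

The upper bound extends to weakly Lagrangian distributions. By \cite[Section 4]{GW}, a $\delta$-Lagrangian distribution with respect to $\mathcal L$ has, microlocally, the form \eqref{eq:u} with $\|\partial^\alpha a\|_{L^2}=O(h^{-\delta|\alpha|})$.

\begin{corollary}\label{cor:delta}
Let $H,\Omega,n,p$ be as in Theorem~\ref{thm:main} and let $\delta\in[0,1]$. Then for all $\ep>0$,
\[
\EE\,\sup_a\|u_h\|_{L^p(\Omega)}^p\le C_\ep h^{-\nu_n(p)-pn\delta/2-\ep}.
\]
Here the supremum is over all $a$ supported in a fixed ball with $\|\partial^\alpha a\|_{L^2}\le h^{-\delta|\alpha|}$ for $|\alpha|\le n$.
\end{corollary}

The proof also applies to \emph{Tarry's problem}. Let $\PP_d$ be the space of real polynomials on $\RR^n$ of degree at most $d$, modulo constants, with Lebesgue measure. The problem asks when the integral
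\[
T_{n,d}(p)=\int_{\PP_d}\Big|\int_{[0,1]^n}e^{iP(\xi)}\,d\xi\Big|^p\,dP
\]
converges. It was solved for $n=1$ by Arkhipov, Chubarikov and Karatsuba \cite{ACK}, for $d=2$ by Mockenhaupt \cite{Mo}, and for $n=2$ by Basu, Guo, Zhang and Zorin-Kranich \cite{BGZZ}.

\begin{corollary}\label{cor:tarry}
Let $n\ge3$ and $d\ge2(n+1)^2$. Then $T_{n,d}(p)$ is finite for $p>\binom{n+d}{n+1}+n$ and infinite for $1\le p<\binom{n+d}{n+1}+n$.
\end{corollary}

The closest rigorous work is \cite{BGZZ}. From it we take the bound of an oscillatory integral by a sublevel set of its phase, and the strategy of counting the polynomials that have a large sublevel set. In place of a classification, we use linear boxes. We enclose most of the sublevel set in a box within which it is not concentrated near any hyperplane. Boxes are easy to count, and the best ones are those of the germs $g_{d,j}$. The main work is to show that a sublevel set which is \emph{curved} inside its box never does better.

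We expect the formula of Theorem~\ref{thm:main} to hold for all $n$ and $p\geq 2$. For $n\ge3$ and $p<S_{d_0}$, however, we prove only the lower bound. Nor do we determine the logarithmic factors hidden in $h^{\pm\ep}$.

Section~\ref{sec:lower} treats the germs $g_{d,j}$ and proves the lower bound. Section~\ref{sec:red} reduces the upper bound to an estimate on a single box. That estimate is proved for $n=2$ in Section~\ref{sec:two} and for general $n$ in Section~\ref{sec:beyond}, which ends with Tarry's problem.

Throughout, $L=\log(1/h)$, $t_+=\max(t,0)$, and $|w|=\sum w_i$ for a vector of weights. Implied constants are independent of $h$.

\section{Sums of powers}\label{sec:lower}

We first record the shape of $\nu_n$. Put $\beta(p)=np/2-\nu_n(p)$, so that $\beta$ is the minimum of the affine functions $pA_{d,j}+\gamma_{d,j}$. The function indexed by $(d,n)$ equals the one indexed by $(d+1,0)$. Those indexed by $(d,j-1)$ and $(d,j)$ cross at
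\[
p_{d,j}=S_d-n+2j,\qquad 1\le j\le n .
\]
We have $S_{d+1}-S_d=N_d\ge2n-2$. So in lexicographic order the $p_{d,j}$ are nondecreasing, while the slopes $A_{d,j}$ decrease. Hence $\nu_n=0$ on $[2,p_{2,1}]=[2,4]$, $\nu_n$ is affine between consecutive points $p_{d,j}$, and
\begin{equation}\label{eq:beta}
\beta(p_{d,j})=N_d-1+\frac{j(j-1)}{d+1}-\frac{(n-j)(n-j+1)}{d}.
\end{equation}
We will often use the identity
\begin{equation}\label{eq:sum}
\sum_{0<|\alpha|\le d}(1-\alpha\cdot w)=N_d-1-S_d|w|,\qquad w\in\RR^n .
\end{equation}
By Fernique's theorem, any fixed $C^k$ norm of $H$ on a compact set is at most $L$ outside an event of probability $O(h^\infty)$. Since $|u_h|\lesssim h^{-n/2}$, we always discard this event.

The following argument makes Berry's count precise for the germs $g_{d,j}$.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Fix $g=g_{d,j}$. Let $w_i=1/(d+1)$ for $i\le j$ and $w_i=1/d$ for $i>j$. We may assume $a(0)\ne0$. Take $\ep$ small, $D\ge(n+2)/\ep$, and $\eta=\ep/\dim\PP_D$.

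Let $v_h$ be \eqref{eq:u} with amplitude $\chi(\xi/h^\ep)$, where $\chi\in C_c^\infty$ equals $1$ near $0$. The function $\chi(\xi/h^\ep)/a(\xi)$ has Fourier transform of $L^1$ norm $O(1)$, with mass $O(h^\infty)$ at frequencies above $h^{-1/2}$. So $v_h$ is, up to $O(h^\infty)$, a bounded superposition of translates of $u_h$ by $O(h^{1/2})$. By Minkowski's inequality it suffices to bound $\EE|v_h(x)|^p$ from below, uniformly for bounded $x$.

Write $\xi=(z,y)\in\RR^j\times\RR^{n-j}$. Let $\mathcal O$ be the set of monomials $z_i^d$, $y_l^{d-1}$, $z_iy_l^{d-1}$. Let $q$ range over the span of the other monomials of $\PP_D$, and let $\Lambda$ be a linear map $\RR^j\to\RR^{n-j}$. The map
\begin{equation}\label{eq:normal}
(\xi_0,\Lambda,q)\longmapsto (g+q)\big(z-z_0,\;y-y_0-\Lambda(z-z_0)\big)\in\PP_D
\end{equation}
is a local diffeomorphism at $0$, because its derivatives in $\xi_0$ and $\Lambda$ are nonzero multiples of the elements of $\mathcal O$. Let $\mathcal G$ be the image of the set
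\[
|\xi_0|\le h^{2\ep},\qquad|\Lambda|\le h^\ep,\qquad|q_\alpha|\le h^{\eta+(1-\alpha\cdot w)_+}.
\]
Note that $\alpha\cdot w\le1$ if $|\alpha|\le d$, and $\alpha\cdot w\ge1$ otherwise. The sum of $1-\alpha\cdot w$ over $\mathcal O$ is $A_{d,j}+j(n-j)/(d(d+1))$. So \eqref{eq:sum} gives $|\mathcal G|\gtrsim h^{\gamma_{d,j}+C\ep}$, with $C=C(n)$.

The Taylor polynomial $P\in\PP_D$ of $x\cdot\xi-H(\xi)$ at $0$ has a positive continuous density. It therefore lies in $\mathcal G$ with probability $\gtrsim h^{\gamma_{d,j}+C\ep}$. Replacing the phase by $P$ changes $h^{n/2}|v_h(x)|$ by $O(h^n)$.

Let $P\in\mathcal G$. Undo the affine map in \eqref{eq:normal} and substitute $h^{w_i}s_i$ for the $i$-th variable. The integral becomes $h^{A_{d,j}}$ times an integral in $s$, whose phase tends to $g$ and whose amplitude tends to $1$, locally uniformly.

Decompose this integral smoothly into quasi-homogeneous shells $s_i=\rho^{w_i}s_i'$, with $|s'|\approx1$ and $\rho\ge1$ dyadic. Only shells with $h\rho\lesssim1$ occur. On each, the phase is $\rho\,(g(s')+O(h^\eta))$ in $C^\infty$, and $\nabla g\neq0$. Each derivative of the amplitude costs at most $\rho^{1/(d+1)}$. Integration by parts thus bounds the shell by $O(\rho^{-1})$, uniformly in $h$ and $P$.

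Hence the integral in $s$ converges to $\int e^{ig}\,ds$, uniformly in $P\in\mathcal G$. This is a product of the nonzero numbers $\int_\RR e^{it^m}dt$, $m\in\{d,d+1\}$. We conclude that $\EE|v_h(x)|^p\gtrsim h^{-p\kappa_{d,j}+\gamma_{d,j}+C\ep}$.
\end{proof}

\section{Sublevel sets and boxes}\label{sec:red}

Let $Q$ be any cube centered at $0$ whose side is at most a small constant $c(n)$. For $P\in\PP_D$ let $\|P\|$ be the largest absolute value of a nonconstant coefficient, and set
\[
V(P)=\sup_{t\in\RR}\big|\{\xi\in Q:|P(\xi)-t|\le h\}\big| .
\]
The stationary set theorem \cite[Theorem 1.1]{BGZZ}, applied to polynomials, states that
\begin{equation}\label{eq:BGZZ}
\Big|\int_Q e^{iP/h}\,d\xi\Big|\le C(n,D)\,V(P).
\end{equation}
Our main estimate is the following. Its constants do not depend on $Q$.

\begin{proposition}\label{prop:main}
Let $p=p_{d,j}$, where either $n=2$, or $n\ge3$ and $d\ge d_0$. Let $D>d$. Then for all $\ep>0$,
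\[
\int_{\{P\in\PP_D:\|P\|\le1\}}V(P)^p\,dP\lesssim h^{\beta(p)-\ep}.
\]
\end{proposition}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}, given Proposition~\ref{prop:main}]
By H\"older's inequality and the shape of $\nu_n$, we may assume $p=p_{d,j}$ as in the proposition. We must show that the integral in \eqref{eq:u} has $p$-th moment $O(h^{\beta(p)-C\ep})$. Errors $O(h^n)$ in the integral are harmless, as $\beta(p)\le np/2$. If $|x|\ge L^2$, the integral is $O(h^n)$ by integration by parts, so let $|x|\le L^2$.

Cover the support of $a$ by $O(h^{-n\ep})$ essentially disjoint cubes of side $h^\ep$. Write $a$ as a superposition of exponentials $e^{i\eta\cdot\xi}$, and discard $|\eta|>h^{-1}$. By Minkowski's inequality it suffices to treat one cube, with amplitude $1$ and phase $(x+h\eta)\cdot\xi-H(\xi)$.

Take $D>d$ with $\ep D\ge n+1$. With error $O(h^n)$, we may replace the phase by its Taylor polynomial $P\in\PP_D$ at the center of the cube. The law of $P$ has a uniformly bounded density, and $\|P\|\le R:=CL^2$. Now apply \eqref{eq:BGZZ} and Proposition~\ref{prop:main} to $P/R$, with $h/R$ in place of $h$. The rescaling costs only a power of $L$.
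\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:delta}]
Let $u_h^0$ be \eqref{eq:u} with a fixed amplitude equal to $1$ on the ball. Then $u_h(x)=(2\pi)^{-n}\int\hat a(\eta)u^0_h(x+h\eta)\,d\eta$. By Cauchy--Schwarz,
\[
\sup_a\|u_h\|^2_{L^p(\Omega)}\lesssim\int\langle h^\delta\eta\rangle^{-2n}\|u_h^0\|^2_{L^p(\Omega+h\eta)}\,d\eta .
\]
Take the $L^{p/2}$ norm over $H$, and use the pointwise bound of Theorem~\ref{thm:main}.
\end{proof}

We now localize to a box. A box of \emph{type} $w$, where $0\le w_1\le\dots\le w_n$, is an image of $B_w=\prod[-h^{w_i},h^{w_i}]$ under a rigid motion. Its \emph{rescaled coordinates} $z$ identify it with $[-1,1]^n$. If the box meets $Q$ and $\|P\|\le1$, then
\begin{equation}\label{eq:coef}
P=\text{const}+\sum_{\alpha\ne0}c_\alpha h^{\alpha\cdot w}z^\alpha,\qquad |c_\alpha|\lesssim1,
\end{equation}
and the linear map $P\mapsto(c_\alpha)$ preserves measure.

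Fix $\tau\in(0,1/2)$ and a large constant $C_0=C_0(n)$. A set $E\subset[-1,1]^n$ is \emph{non-flat} if
\[
|E\cap T|\le C_0\sigma^\tau|E|\quad\text{for every slab $T$ of width $\sigma>0$}.
\]
Let $B$ be a box and $\zeta\ge0$. We let $\cA(B,\zeta)$ be the set of $P$ with $\|P\|\le1$ such that, for some $t$, the set
\[
E=\{\xi\in Q\cap B:|P(\xi)-t|\le h\},
\]
viewed in rescaled coordinates, is non-flat and satisfies $h^\zeta/2<2^{-n}|E|\le h^\zeta$. Finally, put
\[
\omega(w)=|w|+\sum_{i<l}(w_l-w_i)=\sum_i(2i-n)w_i .
\]
Roughly speaking, $Q$ meets $h^{-\omega(w)}$ essentially different boxes of type $w$.

\begin{lemma}\label{lem:box}
For $p\ge1$ and any $D$,
\[
\int_{\|P\|\le1}V(P)^p\,dP\lesssim h^{np}+h^{-2np\tau}L^{n+1}\sup_{w,\zeta,B}\,h^{p(|w|+\zeta)-\omega(w)}\,|\cA(B,\zeta)|,
\]
where $B$ ranges over boxes of type $w$.
\end{lemma}

The proof is a version, for convex sets, of Wolff's two-ends reduction \cite{Wo}.

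\begin{proof}
We may assume $V(P)\ge h^n$. Choose $t$ such that $E_0=\{\xi\in Q:|P-t|\le h\}$ has measure at least $V(P)/2$. Choose a convex set $K\subset Q$ that maximizes $|E_0\cap K|/|K|^\tau$ up to a factor of $2$. Comparison with $Q$ gives
\[
|E_0\cap K|\ge\tfrac12|K|^\tau|E_0|\ge\tfrac12|E_0\cap K|^\tau|E_0| .
\]
Hence $|E_0\cap K|\gtrsim|E_0|^{1/(1-\tau)}\gtrsim h^{2n\tau}V(P)$.

Let $B$ be any box containing $K$ with $|B|\lesssim|K|$. By maximality, every convex set $K'\subset B$ satisfies
\[
|E_0\cap K'|\lesssim(|K'|/|B|)^\tau\,|E_0\cap K| .
\]
So $|E_0\cap B|\approx|E_0\cap K|$, and $E_0\cap B$ is non-flat in rescaled coordinates.

By John's theorem there is a type $w$, with dyadic sides and $h^{|w|}\approx|K|$, such that a sufficiently small constant multiple of some box of type $w$ contains $K$. That box still contains $K$ after a translation by a small multiple of its own sides. The same is true after a rotation $\exp M$, where $M$ is skew and $|M_{il}|\le c\,h^{w_l-w_i}$ for $i<l$ in the frame of the box. So the rigid motions $\phi$ with $K\subset\phi B_w$ have Haar measure $\gtrsim h^{\omega(w)}$. They lie in a fixed compact set.

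For each such $\phi$ we have $P\in\cA(\phi B_w,\zeta)$, where $h^\zeta$ is dyadic and
\[
h^{2n}\lesssim h^{2n\tau}V(P)\lesssim h^{|w|+\zeta}.
\]
There are $O(L^{n+1})$ possible pairs $(w,\zeta)$. The lemma follows from Fubini's theorem in $(P,\phi)$.
\end{proof}

Since $\tau$ is arbitrary, Proposition~\ref{prop:main} is reduced to the estimate
\begin{equation}\label{eq:goal}
h^{p(|w|+\zeta)-\omega(w)}\,|\cA(B,\zeta)|\lesssim h^{\beta(p)-\ep},
\end{equation}
uniformly in $w$, $\zeta$ and $B$. From now on, constants may depend on $D$, $\tau$ and $\ep$.

\section{$L^p$ estimates in two dimensions}\label{sec:two}

Let $n=2$, and abbreviate $N=N_d$, $S=S_d$. By \eqref{eq:beta} there are two cases:
\[
p=S+2,\quad\beta=N-1+\frac2{d+1};\qquad\qquad p=S,\quad\beta=N-1-\frac2d .
\]
In both, $\beta\le p$. Note also that $\omega(w)=2w_2$.

Let $P\in\cA(B,\zeta)$, with associated $t$ and $E$. In the rescaled coordinates $z=(X,Y)$, write
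\[
G=P-t=\sum_jf_j(X)Y^j,\qquad G_j=\partial_Y^jG/j!\,.
\]
The set $E$ may follow a complicated curve, and we cannot afford to count such curves. Instead we use the coefficients $f_{j+1},f_{j+2},\dots$ to locate the curve, which in turn constrains $f_j$.

\subsection{The vertical profile}
Partition $E$ according to the dyadic sizes of $\max(h,|G_j|)$, $1\le j\le D$, and let $E'$ be the largest class. Then $|E'|\gtrsim L^{-D}|E|$. There are dyadic multiples $m_j\ge h$ of $h$ such that, on $E'$, we have $|G_j|\le m_j$, and $|G_j|>m_j/2$ whenever $m_j>h$.

For $0<\rho\le1$ let $M(\rho)=\max(h,m_1\rho,\dots,m_D\rho^D)$. Its logarithm is a convex function of $\log\rho$ with integer slopes, so
\[
M(\rho)=h\prod_{l\ge1}\max(1,\rho/\rho_l),\qquad \rho_l=h^{r_l},\qquad r_1\ge r_2\ge\dots\ge0,
\]
with $r_l=0$ for $l>D$. On $E'$ we have $|G_j|\le M(\rho)\rho^{-j}$ for all $j\ge0$. If $\rho_l<1$, there is also an index $k\ge l$ with $|G_k|\approx M(\rho_l)\rho_l^{-k}$ on $E'$. There are $O(L^D)$ possible profiles $(r_l)$, and we may fix one.

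We use an elementary fact about roots. If $|q_0|\lesssim|q_k|\rho^k$ for some $k\ge1$ with $q_k\ne0$, then the polynomial $\sum q_is^i$ has a complex root with $|s|\lesssim\rho$.

If $\rho_1<1$, this shows that $Y$ is within $O(\rho_1)$ of a root of $G(X,\cdot)\not\equiv0$ whenever $(X,Y)\in E'$. So in all cases $|E'|\lesssim\rho_1$, and
\begin{equation}\label{eq:vol}
h^\zeta\lesssim L^Dh^{r_1}.
\end{equation}

For $i+j\le D$ define
\[
v_j=1-(r_1+\dots+r_{j+1})+r_{j+2},\qquad x_{ij}=v_j-iw_1-jw_2 .
\]

\begin{lemma}\label{lem:rows}
The polynomials $P\in\cA(B,\zeta)$ with a given profile lie in a set of measure
\[
\lesssim L^C\prod_{0<i+j\le D}h^{(x_{ij})_+}.
\]
\end{lemma}

\begin{proof}
Let $(X,Y)\in E'$, $j\geq 0$, and $\rho=\rho_{j+2}$. If $\rho<1$, the fact about roots shows that $G_{j+1}(X,\cdot)$ is a nonzero polynomial with a complex root $Y_*$ satisfying $|Y_*-Y|\lesssim\rho$. If $\rho=1$, put $Y_*=0$. In either case, Taylor expansion at $Y$ gives
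\[
|G_j(X,Y_*)|\lesssim M(\rho)\rho^{-j}=h^{v_j}.
\]
The possible values of $Y_*$, and of $G_j(X,Y_*)-f_j(X)$, depend only on $X$ and $f_{j+1},\dots,f_D$. Therefore $f_j(X)$ lies within $O(h^{v_j})$ of one of at most $D+1$ numbers determined by these data.

The set $E'$ is semialgebraic of bounded complexity. Its projection to the $X$-axis is thus a union of $O(1)$ intervals. As $E$ is non-flat and $|E'|\gtrsim L^{-D}|E|$, one of these has length at least $L^{-C}$. So the projection contains $D+1$ consecutive points of a fixed grid of spacing $L^{-C'}$. There are $O(L^{C'})$ choices of these points, and we fix one.

Apply Lagrange interpolation at these points, and recall \eqref{eq:coef}. Given $f_{j+1},\dots,f_D$, each coefficient $c_{ij}$ with $(i,j)\ne(0,0)$ lies within $L^Ch^{x_{ij}}$ of one of $O(1)$ values. It is also bounded. Now integrate over the coefficients of $f_0$, then those of $f_1$, and so on.
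\end{proof}

\subsection{A consequence of non-flatness}
A plane curve of degree $d\ge3$ cannot contain a nonlinear component with multiplicity $d-1$. We need a quantitative form of this remark.

\begin{lemma}\label{lem:curved}
Let $d\ge3$ and let $h$ be small. If $r_{d-1}>\ep$, then
\[
(d+1)w_1\le1-\sum_lr_l+\ep .
\]
\end{lemma}

\begin{proof}
Let $q\ne0$ have degree at most $d$, and consider the common zeros of $\partial_Y^jq$, $0\le j\le d-2$. An irreducible curve in this set is either a vertical line, or divides $q$ to the power $d-1$. In the second case it is again a line, since $2(d-1)>d$. The number of isolated zeros is bounded, by B\'ezout's theorem. So there is $k=k(d)$ such that any $k$ real common zeros include three collinear points.

Let $\Theta(z_1,\dots,z_k)$ be the product of the areas of all triangles with vertices among the $z_i$. Normalize the largest coefficient of $q$ to have modulus $1$. The \L ojasiewicz inequality \cite[Corollary 2.6.7]{BCR} provides $c>0$, independent of $q$, with
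\begin{equation}\label{eq:loj}
\Theta(z_1,\dots,z_k)\lesssim\Big(\sum_{i\le k}\sum_{j\le d-2}|\partial_Y^jq(z_i)|\Big)^c,\qquad z_i\in[-1,1]^2 .
\end{equation}

Suppose the lemma fails, so that $h^{(d+1)w_1}\le h^\ep M(1)$. Since $\rho_1<1$, some coefficient of $G$ has size $\gtrsim M(1)$. By \eqref{eq:coef}, the coefficients of degree greater than $d$ are $O(h^\ep M(1))$. On $E'$, for $j\le d-2$, we have
\[
|G_j|\le M(\rho_{d-1})\rho_{d-1}^{-(d-2)}\le\rho_{d-1}M(1)\le h^\ep M(1).
\]
Let $q$ be the normalized part of $G$ of degree at most $d$. Then \eqref{eq:loj} gives $\Theta\lesssim h^{c\ep}$ on $(E')^k$.

On the other hand, non-flatness shows that $E'$ is not covered by $k^2$ slabs of width $L^{-C}$, for $C$ large. Choosing points of $E'$ one at a time, we obtain $\Theta\ge L^{-C'}$. This is a contradiction for small $h$.
\end{proof}

\subsection{Comparison of exponents}
\begin{proof}[Proof of \eqref{eq:goal} for $n=2$]
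By \eqref{eq:vol} and Lemma~\ref{lem:rows}, it suffices to show that
\[
\Phi:=p(w_1+w_2+r_1)-2w_2+\sum_{0<i+j\le d+1}(x_{ij})_+\ \ge\ \beta-\ep .
\]
Put
\[
c=1-r_1+r_2\le1,\qquad b=w_2+r_2,\qquad e_l=r_2-r_l\quad(l\ge2).
\]
Then $0=e_2\le e_3\le\dots\le r_2$, and
\begin{gather*}
x_{ij}=c-iw_1-jb+(e_2+\dots+e_{j+1})-e_{j+2},\\
p(w_1+w_2+r_1)-2w_2=p(w_1+b)+p(1-c)-2b+2r_2 .
\end{gather*}

Consider the sum of the $x_{ij}$ over $0<i+j\le d$. For $3\le l\le d+2$, the coefficient of $e_l$ in this sum is $\binom{m+1}2-(m+1)$, where $m=d+2-l$. It equals $-1$ for $l=d+1,d+2$, it vanishes for $l=d$, and it is at least $2$ for $l<d$. The two negative terms are absorbed by $2r_2$.

Let $\Phi_0$ be the expression obtained from $\Phi$ by omitting the terms with $i+j=d+1$ and replacing $(x_{ij})_+$ by $x_{ij}$. By \eqref{eq:sum},
\begin{equation}\label{eq:phi0}
\Phi_0\ge p(1-c)+(N-1)c+(p-S)w_1+(p-S-2)b+2\sum_{2\le l<d}e_l .
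\end{equation}
Observe also that $x_{d+1,0}=c-(d+1)w_1$, and that $p(1-c)+\beta c\ge\beta$.

If $p=S+2$, then \eqref{eq:phi0} gives
\[
\Phi\ge\Phi_0+\tfrac2{d+1}\,x_{d+1,0}\ge p(1-c)+\beta c\ge\beta .
\]

If $p=S$, we use $(x_{0d})_+\ge(1-\frac2d)x_{0d}$ and $x_{0d}\le c-db+e_2+\dots+e_d$. These give
\begin{align*}
\Phi&\ge\Phi_0-\tfrac2d\,x_{0d}+(x_{d+1,0})_+\\
&\ge\beta+\big(2-\tfrac2d\big)\sum_{2\le l<d}e_l-\tfrac2d\,e_d+(x_{d+1,0})_+ .
\end{align*}
For $d=2$ we are done, as $e_2=0$. For $d\ge3$ we have $e_d\le e_{d-1}+r_{d-1}$, and so
\[
\Phi\ge\beta-r_{d-1}+(x_{d+1,0})_+ .
\]
This suffices if $r_{d-1}\le\ep$. Otherwise Lemma~\ref{lem:curved} gives
\[
x_{d+1,0}\ge c-1+\sum_lr_l-\ep\ge r_{d-1}-\ep,
\]
and again $\Phi\ge\beta-\ep$.
\end{proof}

\section{Beyond two dimensions}\label{sec:beyond}

In higher dimensions we exploit non-flatness through interpolation determinants. Write $N_{n,k}=\binom{n+k}n$ and $S_{n,k}=\binom{n+k}{n+1}$. For $Z=(z_1,\dots,z_{N_{n,k}})$ let
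\[
\Delta_k(Z)=\det\big(z_i^\alpha\big)_{i,\,|\alpha|\le k}.
\]
On a box $E$ the largest value of $|\Delta_k|$ is comparable to $|E|^{S_{n,k}}$. We show that on non-flat sets the exponent improves by a fixed factor.

\subsection{Interpolation on non-flat sets}
Call sets $E_0,\dots,E_n$ in a ball of radius $R$ \emph{$\lambda$-transversal} if every simplex with one vertex in each has volume at least $\lambda$. Let $\Ent$ denote differential entropy, so that the uniform measure on $E$ has entropy $\log|E|$. We use three standard facts: the chain rule, the fact that conditioning does not increase entropy, and Gibbs' inequality $\Ent(U)\le-\EE\log f(U)$ for any probability density $f$.

\begin{lemma}\label{lem:ent}
Let $\theta>n/(n+1)$. Let $\mu_0,\dots,\mu_n$ be probability measures of finite entropy on $\lambda$-transversal sets, and let $\bar\mu$ be their average. There is a random $N_{n,k}$-tuple $Z$ with $\EE\sum_i\delta_{z_i}=N_{n,k}\,\bar\mu$ and
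\[
\EE\log|\Delta_k(Z)|\ge\frac{\theta S_{n,k}}{n+1}\sum_i\Ent(\mu_i)-C(n,k,\theta,\lambda,R).
\]
\end{lemma}

We will place the points on a sequence of hyperplanes, as in the classical interpolation scheme of Berzolari and Radon \cite{Ra}, but we choose the hyperplanes at random.

\begin{proof}
We induct on $n$. The case $n=0$ is trivial, all entropies being zero.

Let $X_0,\dots,X_n$ be independent with laws $\mu_0,\dots,\mu_n$. Let $\Pi^l$ be the hyperplane through the $X_i$ with $i\ne l$. Fix $i\ne l$, and let $W$ be the list of the $n-1$ points other than $X_i$ and $X_l$. Let $\varphi(X)$ be the angle, modulo $\pi$, of $X$ about the affine span of $W$. (If $n=1$, let $\varphi(X)=X$, and omit the sine below.) Put
\[
\eta_{il}=\Ent(\varphi(X_i)\mid W).
\]

By transversality, the distance from $X_i$ to the span of $W$ is bounded above and below. The chain rule in cylindrical coordinates therefore gives
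\begin{equation}\label{eq:slice}
\Ent(X_i\mid\Pi^l)\ge\Ent(X_i\mid\Pi^l,W)\ge\Ent(\mu_i)-\eta_{il}-C,
\end{equation}
where the first two entropies are taken within $\Pi^l$.

Let $X_i'$ have law $\mu_i$ and be independent of everything else. Then $\dist(X_i',\Pi^l)\approx|\sin(\varphi(X_i')-\varphi(X_i))|$. Condition on $W$ and $X_i$, and apply Gibbs' inequality to $\varphi(X_i')$, with $f$ proportional to $|\sin(\,\cdot-\varphi(X_i))|^{-s}$ and $s=n/((n+1)\theta)<1$. This gives
\begin{equation}\label{eq:dist}
\EE\log\dist(X_i',\Pi^l)\ge\frac{(n+1)\theta}n\,\eta_{il}-C .
\end{equation}
For $i=l$ the distance is bounded below by transversality.

We now construct $Z$. Independently for $j=0,\dots,k$, choose $l$ uniformly at random, and let $\Pi_j$ be a sample of $\Pi^l$. The conditional laws of the $X_i$, $i\ne l$, given this hyperplane live on $c\lambda$-transversal subsets of it. Apply the inductive hypothesis to them, in degree $k-j$, to obtain a tuple $Z_j\subset\Pi_j$. After averaging over $l$ and $\Pi_j$, its expected counting measure is $N_{n-1,k-j}\,\bar\mu$.

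Let $Z$ be the union of the $Z_j$. We have
\[
\sum_jN_{n-1,k-j}=N_{n,k},\qquad\sum_jjN_{n-1,k-j}=\sum_jS_{n-1,k-j}=S_{n,k}.
\]
Let $\ell_j$ be the signed distance to $\Pi_j$. Consider the products of $\ell_0\cdots\ell_{j-1}$ with the monomials of degree at most $k-j$ in orthonormal coordinates on $\Pi_j$. They form a basis of the polynomials of degree at most $k$, and the change of basis from the standard monomials has determinant $\pm1$. In this basis the evaluation matrix is block triangular. Hence
\[
|\Delta_k(Z)|=\prod_j\Big(|\Delta_{k-j}(Z_j)|\prod_{z\in Z_j}\prod_{j'<j}\dist(z,\Pi_{j'})\Big).
\]

Take logarithms and expectations. By the inductive hypothesis and \eqref{eq:slice}, the determinants contribute at least
\[
\frac{\theta S_{n,k}}{n(n+1)}\sum_{l}\sum_{i\ne l}\big(\Ent(\mu_i)-\eta_{il}\big)-C .
\]
Since $Z_j$ is independent of $\Pi_{j'}$, \eqref{eq:dist} shows that the distances contribute at least
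\[
\frac{S_{n,k}}{(n+1)^2}\cdot\frac{(n+1)\theta}n\sum_l\sum_{i\ne l}\eta_{il}-C .
\]
The terms $\eta_{il}$ cancel in the sum, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:typical}
Let $\theta>n/(n+1)$, let $E$ be non-flat with $|E|>0$, and write $N=N_{n,k}$, $S=S_{n,k}$. Then for some $c=c(n,k,\theta,\tau)>0$,
\[
\big|\{Z\in E^N:|\Delta_k(Z)|\ge c|E|^{\theta S}\}\big|\ge c|E|^N .
\]
\end{lemma}

\begin{proof}
First let $E'\subset E$ have measure at least $|E|/2$. Choose $\sigma$ so that every slab of width $\sigma$ carries less than half of $E'$. Divide $[-1,1]^n$ into $J$ equal cubes, and call a cube heavy if it carries at least $|E'|/(4J)$. The heavy cubes together carry three quarters of $E'$, so they lie in no such slab.

We may therefore choose $n+1$ points in heavy cubes, each at distance at least $\sigma/2$ from the affine span of its predecessors. Take $J$ large in terms of $\sigma$. The intersections of $E'$ with the chosen cubes are then $c$-transversal, and have measure $\gtrsim|E|$. Lemma~\ref{lem:ent}, applied to the uniform measures on them, gives
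\begin{equation}\label{eq:sup}
\sup_{(E')^N}|\Delta_k|\gtrsim|E|^{\theta S}.
\end{equation}

We pass from the supremum to typical tuples by a device of the kind used by Gressman \cite{Gr}. Let $\mu$ be the uniform probability measure on $E$. Let $\mathcal K$ be the set of polynomials $q$ of degree at most $k$ with $\mu(|q|>1)\le1/(2N)$. It is a bounded neighborhood of $0$. Choose $q_1,\dots,q_N\in\mathcal K$ whose coefficient matrix has determinant, of modulus $A$, within a factor $2$ of maximal.

The set $E'=\{z\in E:|q_i(z)|\le1\text{ for all }i\}$ has measure at least $|E|/2$. On $(E')^N$ we have
\[
A|\Delta_k(Z)|=|\det(q_i(z_l))|\le N!\,.
\]
So \eqref{eq:sup} gives $A\lesssim|E|^{-\theta S}$.

By Cramer's rule, every element of $\mathcal K$ has coordinates of modulus at most $2$ in the basis $(q_i)$. For any unit vector $b\in\RR^N$, it follows that $|\sum b_iq_i|>1/(3\sqrt N)$ with $\mu$-probability at least $1/(2N)$. Sample $z_1,\dots,z_N$ in turn, each time taking $b$ orthogonal to the vectors $(q_i(z_l))_i$ already obtained. With probability at least $(2N)^{-N}$ we get $A|\Delta_k(Z)|\ge(3\sqrt N)^{-N}$.
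\end{proof}

\subsection{The estimate on a box}
\begin{lemma}\label{lem:general}
If $k\le D$ and $\theta>n/(n+1)$, then
\[
|\cA(B,\zeta)|\lesssim h^{-(N_k+\theta S_k)\zeta}\prod_{0<|\alpha|\le k}h^{(1-\alpha\cdot w)_+}.
\]
\end{lemma}

\begin{proof}
Fix a tuple $Z$ in $[-1,1]^n$ with $|\Delta_k(Z)|\gtrsim h^{\theta S_k\zeta}$. Let $\cA_Z$ be the set of $P$ with $\|P\|\le1$ such that, for some $t$, $|P-t|\le h$ at all points of $Z$.

Let $I=\{\alpha:|\alpha|\le k,\ \alpha\cdot w<1\}$, which contains $0$. By Laplace expansion, some $|I|$ of the points give a minor $\det(z_i^\alpha)_{\alpha\in I}$ of size $\gtrsim h^{\theta S_k\zeta}$. Fix the coefficients $c_\alpha$, $\alpha\notin I$, in \eqref{eq:coef}, and regard the constant term of $P-t$ as a further variable $c_0$. The conditions $|P-t|\le2h$ at these $|I|$ points confine $(c_\alpha)_{\alpha\in I}$ to a set of volume
\[
\lesssim h^{-\theta S_k\zeta}\prod_{\alpha\in I}h^{1-\alpha\cdot w}.
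\]
For each $P\in\cA_Z$, the conditions hold for an interval of values of $c_0$ of length at least $h$. Hence
\[
|\cA_Z|\lesssim h^{-\theta S_k\zeta}\prod_{0<|\alpha|\le k}h^{(1-\alpha\cdot w)_+}.
\]

By Lemma~\ref{lem:typical}, each $P\in\cA(B,\zeta)$ belongs to $\cA_Z$ for a set of such tuples $Z$ of measure $\gtrsim h^{N_k\zeta}$. Fubini's theorem completes the proof.
\end{proof}

\begin{proof}[Proof of \eqref{eq:goal} for $n\ge3$]
Let $d\ge d_0$. We claim that, for $\theta$ sufficiently close to $n/(n+1)$,
\begin{equation}\label{eq:margin}
N_{d+1}+\theta S_{d+1}\le S_d-n+2 .
\end{equation}
Indeed, $S_{d+1}=S_d+N_d$, $S_d=dN_d/(n+1)$ and $N_{d+1}=(1+\frac n{d+1})N_d$. So it is enough that
\[
\frac d{(n+1)^2}>2-\frac1{n+1}+\frac n{d+1}+\frac{n-2}{N_d}.
\]
This holds because the left side is at least $2$, while each of the last two terms is less than $1/(2n+2)$.

Let $p=p_{d,j}$, and apply Lemma~\ref{lem:general} with $k=d+1$. By \eqref{eq:margin}, the total coefficient of $\zeta$ in the exponent is nonnegative. The left side of \eqref{eq:goal} is therefore $O(h^\Phi)$, where
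\[
\Phi=\sum_i(p+n-2i)w_i+\sum_{0<|\alpha|\le d+1}(1-\alpha\cdot w)_+ .
\]
We now use the inequality $t_+\ge\lambda t$, valid for $\lambda\in[0,1]$, with the following weights:
\begin{itemize}
\item $\lambda=1-2(i-j)/d$ for the monomial $z_i^d$, when $i>j$;
\item $\lambda=1$ for every other monomial of degree at most $d$;
\item $\lambda=2(j-i)/(d+1)$ for the monomial $z_i^{d+1}$, when $i<j$;
\item $\lambda=0$ for the remaining monomials.
\end{itemize}
These lie in $[0,1]$ because $d\ge2n$. By \eqref{eq:sum},
\[
\Phi\ge N_d-1+\sum_i2(j-i)w_i+\sum_{i<j}\frac{2(j-i)}{d+1}\big(1-(d+1)w_i\big)-\sum_{i>j}\frac{2(i-j)}d(1-dw_i).
\]
All the $w_i$ cancel, and by \eqref{eq:beta} the right side equals $\beta(p)$.
\end{proof}

This completes the proof of Proposition~\ref{prop:main}, and hence of Theorem~\ref{thm:main}.

\subsection{Tarry's problem}
\begin{proof}[Proof of Corollary~\ref{cor:tarry}]
Put $p_*=S_d+n$. Apply Lemmas~\ref{lem:box} and~\ref{lem:general} with $k=D=d$ and exponent $p_*$. By \eqref{eq:margin} the coefficient of $\zeta$ is again nonnegative. By \eqref{eq:sum} the rest of the exponent is at least
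\[
N_d-1+\sum_i2(n-i)w_i\ge N_d-1 .
\]
Since $np_*\ge N_d$, we obtain $\int_{\|P\|\le1}V(P)^{p_*}dP\lesssim h^{N_d-1-\ep}$.

When $\|P\|\approx1$, the standard sublevel set bound for polynomials gives $V(P)\lesssim h^{1/d}$. Divide $[0,1]^n$ into $O(1)$ small cubes and use \eqref{eq:BGZZ}. For $p>p_*$, the shell $\|P\|\approx1/h$ then contributes $O(h^{(p-p_*)/d-\ep})$ to $T_{n,d}(p)$. This is summable over dyadic $h$.

For divergence we use phases concentrated near a hyperplane, as in the case $n=2$ \cite{BGZZ}. By Minkowski's inequality and translation invariance in $\PP_d$, it suffices to prove divergence with a smooth amplitude $\chi\ge0$ supported inside the cube. Translate so that $\chi(0)>0$, and write $\xi=(z,y)\in\RR^{n-1}\times\RR$.

Use \eqref{eq:normal} with $D=d$, $g=y^d$ and $z_0=0$, omitting from $q$ the $n$ monomials $y^{d-1}$ and $z_iy^{d-1}$. This is again a local diffeomorphism. Take $|y_0|,|\Lambda|\le h^\ep$, and let the coefficient of $z^\alpha y^l$ in $q$ be at most $h^{\ep+1-l/d}$ in modulus. By \eqref{eq:sum}, the resulting polynomials $P$ fill a set of measure $\gtrsim h^{N_d-1-p_*/d+C\ep}$.

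The argument of Section~\ref{sec:lower}, applied in the variable $y$ uniformly in $z$, shows that $|\int\chi e^{iP/h}d\xi|\gtrsim h^{1/d}$ for these $P$. The polynomials $P/h$ therefore contribute $\gtrsim h^{(p-p_*)/d+C\ep}$ to the integral over $\PP_d$. If $p<p_*$ and $\ep$ is small, this is unbounded as $h\downarrow0$.
\end{proof}

\end{document}
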